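\documentclass[oneside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gen}{\mathscr{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}

\title[Dimension thresholds for reversible IPS]{Sharp dimension thresholds for the long-time behaviour of reversible interacting particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
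\keywords{Interacting particle systems, Gibbs measures, relative entropy, attractor, periodic orbits}
\subjclass{Primary 82C22; Secondary 60K35}

\begin{document}

\begin{abstract}
We determine the dimensions in which reversibility rules out non-Gibbsian stationary measures and time-periodic orbits for short-range interacting particle systems with positive rates, without assuming translation invariance. In one and two dimensions every limit point of the dynamics is a Gibbs measure. In three dimensions there are no periodic orbits, but there is a finite-range stochastic Ising model with a stationary measure that is not Gibbs. In every dimension from four on there is a reversible system with a non-trivial periodic orbit.
\end{abstract}
\maketitle

\section{Introduction and motivation}

A reversible Markov chain on a finite state space loses relative entropy until it has reached equilibrium. For an interacting particle system on $\Z^d$ this mechanism is less decisive, because whatever is lost in a finite region may be replaced from outside. Must every stationary measure still be a Gibbs measure? Can the law of the system be periodic in time?

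In the translation-invariant setting these questions are answered by the free energy technique of Holley \cite{Hol71}, see also \cite{Lig05,JKu19}. Without translation invariance, Holley and Stroock \cite{HS77} showed that all stationary measures of a stochastic Ising model in $d\le 2$ are Gibbs. Jahnel and K\"oppl \cite{JK23} extended this to periodic orbits and to a general class of short-range reversible systems, again for $d\le2$, and they expect a similar statement for $d\ge3$. Lammers and Toninelli \cite{LT22} constructed a non-Gibbsian stationary measure on a tree, using unbounded couplings. They record the question on $\Z^d$, $d\ge3$, as open.

For finite-range systems in $d=1$, all limit points are stationary even without reversibility, by the theorems of Mountford \cite{Mou95} and of Ram\'irez and Varadhan \cite{RV96}. Non-reversible systems do have periodic orbits in $d\ge3$ \cite{JKu14}, and with long-range interactions also in $d\le 2$ \cite{JK24}.

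In this article we answer both questions, in every dimension, for the class of systems considered in \cite{JK23}. For $d\le2$ we show that every limit point, from every initial distribution, is a Gibbs measure. We also exclude periodic orbits in $d=3$. Both ranges are optimal: non-Gibbsian stationary measures appear in $d=3$, already for finite-range interactions, and periodic orbits appear in $d=4$. So a reversible system can be kept in motion by free energy that flows in from infinity. Our examples have inhomogeneous many-body interactions, and the periodic one has unbounded range. We make no claim about translation-invariant rates in $d\ge 3$ beyond the positive results just stated.

The positive results combine two ideas. The first is the estimate of \cite{HS77}, in the form used in \cite{JK23}, which we turn into a bound of order $R^{d-2}$ on the long-run dissipation in a cube of radius $R$. Deterministic analogues of this bound are due to Gallay and Slijep\v{c}evi\'c \cite{GS01,Sli13}. The second is the comparison of the process with a time-shifted copy, as in \cite{Mou95,RV96}. For reversible dynamics we show that the cost of a space-dependent time shift is proportional to the local dissipation. This is a spatially resolved relative of the thermodynamic uncertainty relation \cite{BS15,DS20}, and it allows a logarithmic cut-off of Mermin--Wagner type in space-time.

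\subsection{Structure of the manuscript}
Section~\ref{s:setting} fixes the notation, Section~\ref{s:results} contains the main results, and Section~\ref{s:strategy} explains the proofs. The positive results are proved in Section~\ref{s:nogo}. The two examples are constructed in Sections~\ref{s:stat} and~\ref{s:per}, which are independent of each other. Section~\ref{s:open} lists what remains open.

\section{Setting and notation}\label{s:setting}

Let $\Omega=\{1,\dots,q\}^{\Z^d}$. We write $|x|$ for the maximum norm and $\Lambda_R(z)=\{x:|x-z|\le R\}$. The configuration $\eta^{x,i}$ is obtained from $\eta$ by setting the spin at $x$ to $i$, and $\nabla_{x,i}f(\eta)=f(\eta^{x,i})-f(\eta)$. Sums over $i$ run over $i\ne\eta_x$, and for $q=2$ we omit $i$. Let $\delta_xf=\sup_{\eta,i}|\nabla_{x,i}f(\eta)|$. A function is \emph{local} if it depends on finitely many spins.

\subsection{Gibbs measures and interacting particle systems}
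For a specification $\gamma=(\gamma_\Lambda)$, let $\mathscr G(\gamma)$ be the set of its Gibbs measures \cite{Geo11}. We consider generators
\[
\gen=\sum_x\gen_x,\qquad \gen_xf(\eta)=\sum_i c_x(\eta,i)\nabla_{x,i}f(\eta).
\]
Under the assumptions of Section~\ref{s:results}, $\gen$ generates a Feller semigroup $(P_t)$ and the local functions form a core. Moreover, the semigroups $P^V_t$ generated by $\sum_{x\in V}\gen_x$ converge strongly to $P_t$ as the finite set $V$ increases to $\Z^d$, see \cite[Section I.3]{Lig05}.

\subsection{Relative entropy loss}
We write $h(\nu|\mu)$ for the relative entropy and use the entropy inequality $\nu(F)\le h(\nu|\mu)+\log\mu(e^F)$. Consider a finite system whose rates satisfy detailed balance with respect to $\mu$, and let $\nu=\varphi\mu$ be a positive probability measure. Put
\[
a=\nu(\eta)c_x(\eta,i),\qquad b=\nu(\eta^{x,i})c_x(\eta^{x,i},\eta_x).
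\]
Then $\nu(\gen_xF)=\frac12\sum_{\eta,i}(a-b)\nabla_{x,i}F$ and $b/a=\varphi(\eta^{x,i})/\varphi(\eta)$. The \emph{dissipation at $x$} is
\begin{equation}\label{e:alpha}
\alpha_x:=-\nu(\gen_x\log\varphi)=\frac12\sum_{\eta,i}(a-b)\log\frac ab\ \ge\ 2\sum_{\eta,i}(\sqrt a-\sqrt b)^2 .
\end{equation}
With $\D_x(g)=\sum_i\mu((\nabla_{x,i}g)^2)$, this and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:basic}
\D_x(\sqrt\varphi)\le C\alpha_x,\qquad \sum_{\eta,i}|a-b|\le C\sqrt{\alpha_x},\qquad |\nu(\gen_xF)|^2\le C\alpha_x\sum_i\nu((\nabla_{x,i}F)^2),
\end{equation}
where $C$ depends only on $q$ and on upper and lower bounds for the rates.

\subsection{Time-stationary measures, orbits, and the attractor}
Let $\mathscr S$ be the set of stationary measures, and $\mathscr O$ the set of $\nu$ with $\nu P_T=\nu$ for some $T>0$. The attractor $\mathscr A$ consists of all weak limits of $\nu P_{t_n}$ with $\nu$ arbitrary and $t_n\uparrow\infty$. Clearly $\mathscr S\subset\mathscr O\subset\mathscr A$.

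\section{Main results}\label{s:results}

\subsection{Assumptions on the transition rates and the specification}
We use the conditions of \cite{JK23}.

\medskip\noindent\textbf{Conditions for the specification.}
\begin{enumerate}[\bfseries (S1)]
\item $\gamma$ is quasilocal.
\item The single-site probabilities $\gamma_x(\eta_x|\eta_{x^c})$ are bounded below, uniformly in $x$ and $\eta$.
\item $\sum_v|v|\sup_x\delta_{x+v}\gamma_x<\infty$.
\end{enumerate}
\textbf{Conditions for the rates.}
\begin{enumerate}[\bfseries (R1)]
\item The rates are uniformly bounded above.
\item The rates are continuous.
\item The rates are uniformly bounded below by a positive constant.
\item $\sum_{v\ne0}|v|\Gamma(v)<\infty$, where $\Gamma(v)=\max_\pm\sup_{x,i}\delta_{x\pm v}c_x(\cdot,i)$.
\end{enumerate}
In \cite{JK23}, (R4) is written for the total rate at a site but applied to the individual rates. The two versions agree for $q=2$.

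We call a system \emph{admissible} if these conditions hold and some measure in $\mathscr G(\gamma)$ is reversible. By \cite[Proposition 5.2]{JK23} and continuity, the rates then satisfy detailed balance with respect to $\gamma$ in every configuration. The main theorem of \cite{JK23} states that $\mathscr O=\mathscr S=\mathscr G(\gamma)$ for admissible systems in $d\le2$.

Our examples are \emph{stochastic Ising models}. By this we mean that $q=2$ and $c_x=e^{-\nabla_xH/2}$, where $H$ is a formal sum of local functions and each site enters finitely many of them. Such a model is admissible for the specification defined by $H$ as soon as
\begin{equation}\label{e:adm}
\sup_x\|\nabla_xH\|_\infty<\infty,\qquad \sum_{v\neq0}|v|\sup_x\|\nabla_x\nabla_{x+v}H\|_\infty<\infty .
\end{equation}

\begin{theorem}\label{t:nogo}
Consider an admissible system. For every local $f$ there is a constant $C_f$ such that the following holds for all large $t$ and all initial distributions $\nu$.
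\begin{enumerate}[i.]
\item If $d\le2$, then $|\nu P_t\gen f|^2\le C_f/\log t$. Consequently
\[
\mathscr A=\mathscr O=\mathscr S=\mathscr G(\gamma).
\]
\item If $d=3$, then $t^{-1}\int_t^{2t}|\nu P_s\gen f|^2ds\le C_f/\log t$. Consequently $\mathscr O=\mathscr S$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:stat}
For every $d\ge3$ there is a stochastic Ising model with a uniformly bounded finite-range potential that has a stationary measure which is not Gibbs.
\end{theorem}

\begin{theorem}\label{t:per}
For every $d\ge4$ there is an admissible stochastic Ising model with $\mathscr O\ne\mathscr S$.
\end{theorem}

\begin{corollary}
The identity $\mathscr S=\mathscr G(\gamma)$ holds for all admissible systems on $\Z^d$ if and only if $d\le2$, and the same is true of $\mathscr A=\mathscr G(\gamma)$. The identity $\mathscr O=\mathscr S$ holds for all admissible systems on $\Z^d$ if and only if $d\le3$.
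\end{corollary}

\section{Proof strategy}\label{s:strategy}

\subsection{Dissipation and time shifts}
Theorem~\ref{t:nogo} follows from three estimates that hold in every dimension. Fix a finite set $V$ and $\omega\in\Omega$, and start the dynamics in $V$ from $\omega$ with the spins outside $V$ frozen. This chain is reversible for $\mu=\gamma_V(\cdot|\omega)$. Let $\nu_t=\varphi_t\mu$ be its law and $\alpha_x(t)$ its dissipation, with $\alpha_x=0$ for $x\notin V$. The constants below do not depend on $V$ or $\omega$.

The first estimate strengthens the positive-mass property of \cite{JK23}.

\begin{proposition}[Finite energy]\label{p:fe}
There is $c>0$ such that $\nu_t(\eta^{x,i})\ge c\,\nu_t(\eta)$ for all $t\ge1$, $x\in V$, $\eta$ and $i$.
\end{proposition}

\begin{proposition}[Dissipation bound]\label{p:diss}
For all $z\in\Z^d$, integers $R\ge1$, $t\ge1$ and $\tau>0$,
\[
\int_t^{t+\tau}\sum_{x\in\Lambda_R(z)}\alpha_x(u)\,du\le C(R^d+\tau R^{d-2}).
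\]
\end{proposition}

With the summable weights $\Gamma_*(v)=|v|\Gamma(v)$ for $v\ne0$ and $\Gamma_*(0)=1$, let
\[
A_k(t)=\sum_v\Gamma_*(v)\int_{t-2^{k+1}}^t\ \sum_{x\in\Lambda_{2^{k+1}}(v)}\alpha_x(u)\,du .
\]

\begin{proposition}[Time-shift inequality]\label{p:shift}
Let $f$ depend only on the spins in $\Lambda_{2^{k_0}}(0)\subset V$. If $k_1\ge k_0$ and $t\ge1+2^{k_1+1}$, then
\[
|\nu_t(\gen f)|^2\le\frac{C\|f\|_\infty^2}{(k_1-k_0+1)^2}\sum_{k=k_0}^{k_1}4^{-k}A_k(t).
\]
\end{proposition}

So the law cannot move unless the dissipation in a space-time box of size $R$ is much larger than $R^2$. Proposition~\ref{p:diss} forbids this at all times if $d\le2$, and on average if $d=3$.

\subsection{A transient network of rotors}
For Theorem~\ref{t:stat} we build macroscopic rotors from low-temperature Potts models and couple them into a network that transmits a torque. We drive a large finite part of the network at its boundary. Since the network is transient, the total dissipation stays bounded below. Since distant rotors almost never slip against each other, the dissipation cannot escape to infinity. A limit of the driven stationary measures therefore carries a current.

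\subsection{A cascade of frequency multipliers}
For Theorem~\ref{t:per} we use a sequence of larger and larger levels. Each consists of many units that respond strongly to a weak field. Each level oscillates slowly and drives the previous one at a multiple of its own frequency. For $d\ge4$ the levels can be made so large that the resulting timing errors are summable.

\section{Proof of the positive results}\label{s:nogo}

In the proofs of the three propositions, $\gen$ and $P_t$ refer to the chain in $V$.

\subsection{The finite-energy property}
\begin{proof}[Proof of Proposition~\ref{p:fe}]
By the Markov property it suffices to take $t=1$. Let $N_y$ be the number of jumps of the path $\sigma$ at $y$ during $[0,1]$, and let $Z_x=\sum_{y\ne x}\Gamma(y-x)N_y$. Let $\mathbb Q$ be the law of a single spin that starts from $\omega_x$ and jumps to each other state at rate one.

By Girsanov's formula, the density of $\sigma$ with respect to independent spins of this kind is proportional to $\exp(-\int_0^1\sum_{y,i}c_y(\sigma_s,i)ds)$ times the product of the rates of all jumps. Replacing the trajectory at $x$ by the constant one changes the logarithm of this density by at most $C(1+N_x+Z_x)$. Hence, given all other trajectories, the trajectory at $x$ has a law proportional to $e^G\mathbb Q$, where
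\begin{equation}\label{e:G}
|G|\le C(1+N_x+Z_x).
\end{equation}

Condition also on $\sigma_1(x)=\eta_x$. The resulting law $\mathbb P'$ is proportional to $e^G\mathbb Q'$ for a bridge $\mathbb Q'$ of $\mathbb Q$, and $N_x$ has all exponential moments under $\mathbb Q'$. By Jensen's inequality,
\[
h(\mathbb P'|\mathbb Q')\le\mathbb P'(G)-\mathbb Q'(G)\le C_1\big(1+Z_x+\mathbb P'(N_x)\big).
\]
The entropy inequality applied to $sN_x$ gives $(s-C_1)\mathbb P'(N_x)\le C_1Z_x+C(s)$. Choose $s\ge C_1+2C_1\sum_v\Gamma(v)$, with $s>C_1$, and average given $\sigma_1=\eta$. The finite number $m=\max_x\E[N_x|\sigma_1=\eta]$ then satisfies $m\le m/2+C$. Thus $\E[Z_x|\sigma_1=\eta]\le C$.

By \eqref{e:G}, the conditional probability of $\sigma_1(x)=i$ given the other trajectories is at least $ce^{-CZ_x}$. Therefore
\[
\nu_1(\eta^{x,i})\ge\E\big[\ind\{\sigma_1=\eta\}\,ce^{-CZ_x}\big]\ge c'\nu_1(\eta),
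\]
again by Jensen's inequality.
\end{proof}

\subsection{The dissipation bound}
\begin{proof}[Proof of Proposition~\ref{p:diss}]
For $\Lambda\subset V$, let $\bar\varphi$ be the conditional expectation of $\varphi$ under $\mu$ given the spins in $V\setminus\Lambda$. The conditional relative entropy $h_\Lambda=\nu(\log\varphi-\log\bar\varphi)$ lies in $[0,C|\Lambda|]$ by (S2), and
\[
\dot h_\Lambda=-\sum_{x\in V}\alpha_x-\sum_{x\in V\setminus\Lambda}\nu(\gen_x\log\bar\varphi).
\]
Fix $x\in V\setminus\Lambda$ and put $\rho_x=\sum_{y\in\Lambda}\Gamma(x-y)$. Let $\bar a,\bar b$ be the sums of $a,b$ over the spins in $\Lambda$. Changing these spins changes $c_x$ by a factor of at most $e^{C\rho_x}$. The corresponding sums formed with $\mu$ instead of $\nu$ are equal to each other by detailed balance. Hence
\[
|\nabla_{x,i}\log\bar\varphi-\log(\bar b/\bar a)|\le C\rho_x.
\]
The function $(a-b)\log(a/b)$ is convex and homogeneous of degree one, and so subadditive. With \eqref{e:basic} this gives $-\nu(\gen_x\log\bar\varphi)\le\alpha_x+C\rho_x\sqrt{\alpha_x}$. We obtain
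\[
\dot h_\Lambda\le-\sum_{x\in\Lambda}\alpha_x+C\sum_{y\in\Lambda}\sum_{x\notin\Lambda}\Gamma(x-y)\sqrt{\alpha_x}.
\]
Integrate in time and average over $\Lambda=V\cap\Lambda_r(z)$ with $R\le r\le2R$. A pair $(y,y+v)$ is separated for at most $|v|$ values of $r$, so
\[
\int_t^{t+\tau}\!\!\sum_{x\in\Lambda_R(z)}\alpha_x\,du\le CR^d+\frac CR\sum_v|v|\Gamma(v)\int_t^{t+\tau}\!\!\sum_{x\in\Lambda_{2R}(z+v)}\sqrt{\alpha_x}\,du .
\]
Let $D<\infty$ be the supremum of the left side over $z$. Cover each $\Lambda_{2R}(z+v)$ by boundedly many cubes of radius $R$ and use the Cauchy--Schwarz inequality. This gives $D\le CR^d+CR^{-1}\sqrt{\tau R^dD}$, which implies the claim.
\end{proof}

\subsection{The time-shift inequality}
\begin{proof}[Proof of Proposition~\ref{p:shift}]
Let $g_u=P_{t-u}f$ and $e_x(u)=\sum_i\nu_u((\nabla_{x,i}g_u)^2)$. Since $\partial_u\nu_u(g_u^2)=\sum_{x,i}\nu_u(c_x(\cdot,i)(\nabla_{x,i}g_u)^2)$, we have
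\begin{equation}\label{e:var}
\int_0^t\sum_xe_x(u)\,du\le C\|f\|_\infty^2 .
\end{equation}

\emph{Step 1: Commutators.} We claim that for $x\neq y$ and $u\ge1$,
\begin{equation}\label{e:comm}
|\nu_u([\gen_y,\gen_x]g_u)|\le C\,\Gamma(x-y)\sqrt{\alpha_x+\alpha_y}\,\sqrt{e_x+e_y}.
\end{equation}
Indeed,
\begin{align*}
\gen_y\gen_xg(\eta)={}&\sum_{i,j}c_y(\eta,j)\,\nabla_{y,j}c_x(\eta,i)\,\nabla_{x,i}g(\eta^{y,j})\\
&+\sum_{i,j}c_y(\eta,j)c_x(\eta,i)\nabla_{y,j}\nabla_{x,i}g(\eta),
\end{align*}
and the last sum is symmetric in $x$ and $y$. Hence $|[\gen_y,\gen_x]g|\le C\Gamma(x-y)\osc g$, where $\osc$ denotes the oscillation over the two spins at $x$ and $y$.

Both $\gen_x$ and $\gen_y$ are reversible for the conditional law of these two spins under $\mu$. So $[\gen_y,\gen_x]g$ has conditional mean zero, and
\[
|\nu([\gen_y,\gen_x]g)|\le C\Gamma(x-y)\,\mu(\osc\varphi\cdot\osc g).
\]
By (S2) and Proposition~\ref{p:fe}, changing the two spins changes $\mu$, $\nu$ and $\varphi$ by bounded factors. This gives
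\[
\osc\varphi\le C\sqrt\varphi\,\osc\sqrt\varphi,\qquad \mu((\osc\sqrt\varphi)^2)\le C(\alpha_x+\alpha_y),\qquad \nu((\osc g)^2)\le C(e_x+e_y).
\]
Now \eqref{e:comm} follows from the Cauchy--Schwarz inequality.

\emph{Step 2: One scale.} Fix $k\in[k_0,k_1]$. Let $\chi$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and be linear in between. Put $r_x(u)=\max(|x|,t-u)$ and
\[
s_x(u)=\chi(2^{-k}r_x(u)),\qquad F(u)=\sum_xs_x(u)\,\nu_u(\gen_xg_u).
\]
Then $F(t)=\nu_t(\gen f)$ and $F(t-2^{k+1})=0$. By the antisymmetry of the commutator,
\[
F'=\sum_x\dot s_x\,\nu_u(\gen_xg_u)+\frac12\sum_{x,y}(s_x-s_y)\,\nu_u([\gen_y,\gen_x]g_u).
\]
Here $|\dot s_x|\le2^{-k}$, and $\dot s_x=0$ unless $|x|\le2^{k+1}$ and $2^k\le t-u\le2^{k+1}$. Moreover $|s_x-s_y|=2^{-k}w^k_{xy}$, where $w^k_{xy}$ is the length of the part of $[2^k,2^{k+1}]$ that lies between $r_x$ and $r_y$. Note that $\sum_kw^k_{xy}\le|x-y|$, and that $w^k_{xy}=0$ unless $x$ or $y$ lies in $\Lambda_{2^{k+1}}(0)$.

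From \eqref{e:basic}, \eqref{e:comm} and the Cauchy--Schwarz inequality we get
\[
|\nu_t(\gen f)|\le C2^{-k}\sqrt{A_k(t)E_k},
\]
where
\[
E_k=\int_0^t\sum_xe_x\Big(\ind\{2^k\le t-u<2^{k+1}\}+\sum_{y\ne x}\Gamma(x-y)w^k_{xy}\Big)du .
\]

\emph{Step 3: All scales.} By \eqref{e:var} and (R4), $\sum_kE_k\le C\|f\|_\infty^2$. Summing the last estimate over $k$ and applying the Cauchy--Schwarz inequality once more finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nogo}]
Take $k_1=\lfloor\frac12\log_2t\rfloor$. For $d\le2$, Proposition~\ref{p:diss} gives $A_k(t)\le C4^k$. For $d=3$ and $k\le k_1$, it gives
\[
\int_t^{2t}A_k(s)\,ds\le C2^k(8^k+t2^k)\le Ct4^k .
\]
Proposition~\ref{p:shift} now yields both estimates for the chain in $V$, uniformly in $V$ and $\omega$. They extend to $V=\Z^d$ by strong convergence, and to general $\nu$ by Jensen's inequality.

For $d\le2$, every $\nu\in\mathscr A$ therefore satisfies $\nu(\gen f)=0$ for all local $f$ and is stationary. The remaining identity $\mathscr S=\mathscr G(\gamma)$ is part of the theorem of \cite{JK23}. For $d=3$ and $\nu\in\mathscr O$, the function $s\mapsto\nu P_s\gen f$ is continuous and periodic, and its mean square is zero. So $\nu(\gen f)=0$ and $\nu\in\mathscr S$.
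\end{proof}

\section{Construction of a non-Gibbsian stationary measure}\label{s:stat}

We prove Theorem~\ref{t:stat} for $d=3$. For larger $d$ one adds non-interacting spins. In this section $C$ and $c$ are absolute constants, while $C_\beta$ and $c_\beta$ may depend on $\beta$.

\subsection{The model}
Let $\beta$ be a large power of $4$, let $M=\beta^2$, and let $\T=M^{-1}\Z/\Z$. For $u\in\T$, let $|u|$ be the distance to $0$. Choose $k_0$ large depending on $\beta$. For $k\ge k_0$ put
\[
L_k=2^k,\qquad R_k=2^{\beta^{3/2}L_k},\qquad m_k=R_k^{1/8},\qquad \lambda_k=(m_{k_0}\cdots m_k)^{-1}.
\]
Then $R_{k+1}=R_k^2$ and $R_k^{-1/4}\le\lambda_k\le R_k^{-1/8}$. For the finitely many constants $C,c$ that occur below, taking $\beta$ large ensures
\begin{equation}\label{e:scales}
e^{C\beta L_k}\le R_k^{1/100},\qquad e^{-c\beta^2L_k}\le R_k^{-7}.
\end{equation}

\emph{Couplers.} The heights $z\in[R_k,R_{k+1})$ form \emph{stage $k$}. For such $z$, let $\mathcal B_z$ be the set of squares in the standard tiling of $\Z^2$ by squares of side $L_k$ that meet $[0,z]^2$. There is an \emph{ordinary coupler} $(z,B)$ for each $B\in\mathcal B_z$. If $z<R_k+m_k$, there is also a \emph{spine coupler} $(z,B)'$ for each $B\in\mathcal B_{R_k}$. We write $B_v$ for the square of a coupler $v$ and $L_v$ for its side length.

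\emph{Rotors.} A rotor has at most one coupler as its tail and one or two couplers as its heads. There are three types.
\begin{enumerate}[(a)]
\item For $B\in\mathcal B_z$ and $B^*\in\mathcal B_{z+1}$ at distance at most one, a rotor has tail $(z,B)$ and head $(z+1,B^*)$. If a new stage begins at $z+1$, the head is $(z+1,B^*)'$ instead.
\item Each spine coupler $(z,B)'$ is the tail of a rotor whose heads are $(z,B)$ and, if it exists, $(z+1,B)'$.
\item Each coupler $(R_{k_0},B)'$ is the head of a \emph{root}, which has no tail.
\end{enumerate}
Put $\eps_{ve}=1$ if $v$ is the tail of $e$, $\eps_{ve}=-1$ if $v$ is a head of $e$, and $\eps_{ve}=0$ otherwise. We write $e\sim v$ if $\eps_{ve}\ne0$. Every coupler is the head of some rotor and is incident to at most $C$ rotors.

In stage $k$, give the couplers the weights $\lambda_{(z,B)}=\lambda_k$ and $\lambda_{(z,B)'}=(R_k+m_k-z)\lambda_k$. Then
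\begin{equation}\label{e:balance}
\sum_v\eps_{ve}\lambda_v=0\quad\text{for every rotor $e$ that is not a root.}
\end{equation}

A rotor $e$ inherits its height, stage and square from its tail, or from its head if it is a root. Let $S_e$ be the concentric square with five times the side length, and let $L_e$ be the side of $S_e$. Then $S_e\supset B_v$ for all $v\sim e$. The rotor consists of $M$ \emph{sheets} $\sigma_{e,j}\in\T^{S_e}$, $1\le j\le M$. Define
\begin{align*}
H={}&\beta\sum_{e,j}\sum_{\langle x,y\rangle\subset S_e}\ind\{\sigma_{e,j}(x)\ne\sigma_{e,j}(y)\}
+\sum_e\frac{C_0}{L_e}\sum_{x\in S_e}\min_{u\in\T}\sum_j|\sigma_{e,j}(x)-u|\\
&+\sum_v\frac1{L_v}\sum_{x\in B_v}\sum_j\Big|\sum_e\eps_{ve}\sigma_{e,j}(x)\Big|^2,
\end{align*}
where $\langle x,y\rangle$ runs over nearest-neighbour edges and $C_0$ is a large absolute constant. We call the three kinds of terms Potts, alignment and coupler terms.

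Encode each element of $\T$ by $\log_2M$ bits, and place the bits of $\sigma_{e,j}(x)$ at $(x,z)\in\Z^3$, where $z$ is the height of $e$. Each site carries at most $C_\beta$ bits. Replacing every site by a cube of fixed size, and leaving unused spins free, turns $H$ into a uniformly bounded finite-range potential for two-state spins. We consider its stochastic Ising model.

\subsection{The driven finite systems}
Fix $n>k_0$. Keep the couplers of stages at most $n$, and the rotors all of whose couplers are kept. These are the \emph{bulk rotors}. Make each coupler of height $R_{n+1}-1$ the tail of an additional \emph{top rotor} $e$. This is a single variable $\theta_e\in\T$, which enters the coupler term as $\sigma_{e,j}(x)\equiv\theta_e$. Let $\mu\propto e^{-H}$ be the Gibbs measure of this finite system.

For a bulk rotor let
\[
I_e=\min_{u\in\T}\frac1{|S_e|}\sum_{x\in S_e}\sum_j|\sigma_{e,j}(x)-u|,
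\]
and let $\theta_e$ be a minimiser. For a top rotor let $I_e=0$. The \emph{dominant colour} of a sheet is its most frequent value, and $\iota_{e,j}$ is the fraction of its sites with a different value. In both definitions we break ties relative to the spin at a fixed site, so that the definitions commute with adding a constant to all spins concerned. Let $Q_v\in(-\frac12,\frac12]$ represent $\sum_e\eps_{ve}\theta_e$, and put
\[
N=\sum_v\lambda_vQ_v,\qquad \tilde\mu\propto e^N\mu .
\]
Bulk bits flip at rate $e^{-\nabla_xH/2}$. A top rotor jumps by $\pm1/M$ at rate $(\tilde\mu(\text{new})/\tilde\mu(\text{old}))^{1/2}$. Let $\nu=\nu^n$ be the stationary law of this chain, and let $g=\sqrt{\nu/\mu}$.

For a bulk rotor let $\alpha_e$ and $\D_e$ be the sums of $\alpha_x$ and $\D_x(g)$ over its bits, so that $\D_e\le C_\beta\alpha_e$. For a top rotor let $\alpha_e$ be the dissipation \eqref{e:alpha} of its jumps relative to $\tilde\mu$. The generator applied to $\log(\nu/\tilde\mu)$ has mean zero under $\nu$. Hence
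\begin{equation}\label{e:production}
D_n:=\sum_e\alpha_e=-\sum_{x\text{ bulk bit}}\nu(\gen_xN).
\end{equation}

\subsection{Estimates for a single sheet}
The first bound in the next lemma uses the canonical paths of \cite{JS89}. The second is a Peierls estimate.

\begin{lemma}\label{l:sheet}
Fix a sheet of a bulk rotor $e$, and put $L=L_e$ and $\iota=\iota_{e,j}$. Let $\Pi$ be the conditional expectation under $\mu$ given everything outside this sheet. Then
\[
\mu((g-\Pi g)^2)\le e^{C\beta L}\D_e,\qquad \Pi\, e^{c\beta L\iota}\le e^{L/\beta}.
\]
\end{lemma}

\begin{proof}
The conditional law of the sheet is the Potts measure $\mu_0$ with free boundary conditions, tilted by $\exp\sum_xh_x(\sigma(x))$ with $|h_x|\le C/L$.

Join two configurations $\sigma,\sigma'$ by changing their bits one at a time, going through the sites in lexicographic order. If $\xi$ is an intermediate configuration and $\xi'$ is the complementary mixture of $\sigma$ and $\sigma'$, the product of the weights of $\sigma,\sigma'$ is at most $e^{C\beta L}$ times that of $\xi,\xi'$. This is because only $CL$ edges are cut and the total field is at most $CL$. A step of the path together with $\xi'$ determines $(\sigma,\sigma')$, and paths have at most $L^2\log_2M$ steps. The Cauchy--Schwarz inequality along the paths gives the first bound.

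For the second bound, use the random-cluster representation of $\mu_0$ \cite{Gri06}. Edges with different colours at their ends are closed, and an edge is closed with conditional probability at most $Me^{-\beta}$ given all other edges. So any $\ell$ given edges all disagree with probability at most $(Me^{-\beta})^\ell$.

Call the connected components of the duals of the disagreeing edges contours. Two sites of different colours are separated by a contour. At least a fraction $\iota$ of all pairs of sites have different colours, and a contour with $\ell$ edges separates at most a fraction $C\min(1,\ell^2/L^2)$ of all pairs. Therefore $e^{tL\iota}\le\prod(1+Ct\ell^2L^{-1}e^{Ct\ell})$, where the product runs over the contours and $\ell$ is their length. There are at most $L^2C^\ell$ possible contours of length $\ell$. Expanding the product, we get for $0\le t\le c_1\beta$ with $c_1$ small that
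\[
\mu_0(e^{tL\iota})\le\exp\Big(C\beta L\sum_{\ell\ge1}\ell^2(CMe^{-\beta/2})^\ell\Big)\le e^{L/(2\beta)}.
\]
Under $\mu_0$ the dominant colour $\bar\sigma$ is independent of $\iota$, by symmetry. Also, $\sum_xh_x(\sigma(x))$ differs from $\sum_xh_x(\bar\sigma)$ by at most $CL\iota$. Hence
\[
\Pi e^{tL\iota}\le\frac{\mu_0(e^{(t+C)L\iota})}{\mu_0(e^{-CL\iota})}\le\mu_0(e^{(t+C)L\iota})\,\mu_0(e^{CL\iota}),
\]
and the claim follows with $t=c_1\beta/2$.
\end{proof}

A \emph{shift} adds a constant to one sheet. A shift $T'$ in the rotor $e$ changes $H$ by at most $CL_e$, and $\Pi g\circ T'=\Pi g$. Therefore, if $T$ is a bijection with $H\circ T\le H+a$ on a set $E$, the lemma gives
\begin{equation}\label{e:step}
\mu\big(\ind_E\,(g\circ T'\circ T-g\circ T)^2\big)\le e^{a+C\beta L_e}\D_e .
\end{equation}
To \emph{advance} a rotor means to shift its sheets by $1/M$, one after the other. During one advance $H$ changes by at most $CL_e$. At its end $\theta_e$ has increased by $1/M$, and the Potts and alignment terms have their original values.

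\subsection{Slips are rare}
Define the event
\[
\mathsf B_v=\Big\{M\big(\tfrac12-|Q_v|\big)\le\sum_{e\sim v}(2I_e+1)\Big\}.
\]
By the triangle inequality, flipping one bit of $e$ moves $\theta_e$ by at most $(2I_e+1)/M$. Outside $\mathsf B_v$ this cannot move $Q_v$ across $\pm\frac12$. So by \eqref{e:balance}, for every bit $x$ of a bulk rotor $e$ of stage $k>k_0$,
\begin{equation}\label{e:slip}
|\nabla_xN|\le C\lambda_{k-1}\sum_{v\sim e}\ind_{\mathsf B_v}.
\end{equation}

\begin{lemma}\label{l:bad}
For every coupler $v$, with $L=L_v$,
\[
\nu(\mathsf B_v)\le C_\beta\Big(e^{-c\beta^2L}+e^{C\beta L}\sum_{\text{bulk }e\sim v}\D_e\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Impure sheets.} For a bulk rotor $e\sim v$ let $E=\{\sum_j\iota_{e,j}>\beta\}$. Let $\Pi_j$ be the conditional expectation belonging to its $j$th sheet, and let $\Pi_*=\Pi_1\cdots\Pi_M$. Then $\|g-\Pi_*g\|\le\sum_j\|g-\Pi_jg\|$ in $L^2(\mu)$. By Jensen's inequality and $\mu(g^2)=1$,
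\[
\mu(\ind_E(\Pi_*g)^2)\le\sup\,\Pi_M\cdots\Pi_1\ind_E\le e^{ML_e/\beta-c\beta^2L_e}.
\]
The last step uses Markov's inequality and the second bound of Lemma~\ref{l:sheet}, once for each sheet. So $\nu(E)=\mu(\ind_Eg^2)$ satisfies the asserted bound.

It remains to consider $\sigma\in\mathsf B_v$ with $\sum_j\iota_{e,j}\le\beta$ for all bulk rotors $e\sim v$. We construct a sequence of shifts along which the energy never exceeds $H(\sigma)+C\beta L$ and at whose end it is at most $H(\sigma)-c\beta^2L$. Below, $I_e$, $\theta_e$ and $Q_v$ refer to $\sigma$.

\emph{Step 2: Aligning.} For each bulk rotor $e\sim v$, shift its sheets one at a time so that their dominant colour becomes $\theta_e$. Let $d_j$ be the distance by which sheet $j$ is shifted. Up to errors of at most $C\beta$, both $I_e$ and the initial alignment term divided by $C_0L_e$ are equal to $\sum_jd_j$. After $i$ shifts, the latter quantity is at most $\sum_{j>i}d_j+C\beta$, while the coupler terms have grown by at most $C'L\sum_{j\le i}d_j$. Here $C'$ does not depend on $C_0$. For large $C_0$, the energy thus stays below $H(\sigma)+C\beta L$ and ends below
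\[
H(\sigma)-4L\sum_{e\sim v}I_e+C\beta L .
\]

\emph{Step 3: Turning.} Now $\sum_e\eps_{ve}\sigma_{e,j}(x)=Q_v$ for all but $C\beta|B_v|$ pairs $(j,x)$ with $x\in B_v$. Take a rotor with head $v$ and add $t$ to all its spins, where $|t|\le\frac12$. With $\Delta=\frac12-|Q_v|$, we have
\[
|Q_v\pm t|^2-|Q_v|^2\le(\tfrac12-|t|+\Delta)^2-(\tfrac12-\Delta)^2\le2\Delta-|t|/2 .
\]
So the term of $v$ grows by at most $LM(2\Delta-|t|/2)+C\beta L$. For a real representative $u$ of smallest modulus, $|u+t|^2\le u^2+2ut+t^2$. Hence the other coupler terms grow by at most $pt+CLMt^2$, for some $p$ that does not depend on $t$.

Choose the direction in which $pt\le0$, and recall that $M\Delta\le\sum_{e\sim v}(2I_e+1)$. For $|t|\le c_2$ with $c_2$ small, the energy is then at most
\[
H(\sigma)+C\beta L-LM|t|/4 .
\]
Advancing the rotor $\lfloor c_2M\rfloor$ times, forwards or backwards, completes the sequence.

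\emph{Step 4: Summation.} There are at most $C_\beta$ possible sequences, each of length at most $C_\beta$. Let $E$ be the set of configurations that use a given one, and let $T$ be its composition. Then
\[
\nu(E)\le2\mu(\ind_E\,g^2\circ T)+2\mu(\ind_E(g\circ T-g)^2).
\]
The first term is at most $2e^{-c\beta^2L}$, and the second is bounded by telescoping and \eqref{e:step}.
\end{proof}

\subsection{The dissipation does not vanish}
The next lemma is a version of the random-path method for proving transience, see \cite{LP16}.

\begin{lemma}\label{l:thomson}
We have $\inf_nD_n>0$.
\end{lemma}

\begin{proof}
Let $\phi(z)$ be the number of integers in $[0,z)$ that lie in none of the intervals $[R_k,R_k+m_k)$. Then $z/2\le\phi(z)\le z$. For $p$ uniform in $[0,1]^2$, let $B(z)\in\mathcal B_z$ be the square containing $\lfloor\phi(z)p\rfloor$. Consecutive squares are at distance at most one, and $B(z)$ is constant for $R_k\le z\le R_k+m_k$.

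At each coupler of height $z$ with square $B(z)$, select one rotor that has this coupler as its tail. At a spine coupler or at the top there is only one. Otherwise select the rotor leading to $B(z+1)$.

To \emph{turn} a rotor, advance it and then, recursively, turn the selected rotors at its heads, treating the ordinary head first. Turn the root with square $B(R_{k_0})$. This produces a sequence of bijections $T_0=\mathrm{id},T_1,\dots,T_m=T$, in which each step is a shift or a jump of a top rotor by $1/M$. It has three properties.

First, $T$ restores the arguments of all couplers. So it preserves $H$ and every $Q_v$.

Second, while a rotor $e$ of stage $k$ is being advanced, the only disturbed couplers are those of $e$ and at most one waiting spine coupler in each stage up to $k$. Each is displaced by at most $1/M$ in each of the $M$ sheets. Thus $|H\circ T_i-H|\le C\sum_{l\le k+1}L_l\le CL_k$ during these steps.

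Third, a rotor $e$ of stage $k$ and height $z$ is advanced $\xi_e\le1/\lambda_k$ times, and only if its square is $B(z)$. Hence $\E\xi_e\le CR_k^{1/4}L_k^2z^{-2}$. A single top rotor is used, and it is advanced exactly $1/\lambda_n$ times.

Let $v$ be the tail of that top rotor. Each of its jumps restores $Q_v$ from $Q_v-1/M$ modulo one. So each jump changes $N$ by $\lambda_nJ$, where $J\in\{1/M,\,1/M-1\}$ depends only on the initial value of $Q_v$. If step $i$ is such a jump, then \eqref{e:alpha} for $\tilde\mu$ and the second property give, in $L^2(\mu)$,
\[
\|e^{-\lambda_nJ/2}g\circ T_i-g\circ T_{i-1}\|\le e^{CL_n}\sqrt{\alpha_e}.
\]
For the other steps we use \eqref{e:step}. The accumulated exponential factors lie between $e^{-1/2}$ and $e^{1/2}$, so telescoping and \eqref{e:scales} yield
\[
\|e^{-J/2}g\circ T-g\|\le C_\beta\sum_e\xi_eR_{k(e)}^{1/100}\sqrt{\alpha_e},
\]
where $k(e)$ is the stage of $e$.

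The map $T$ preserves $\mu$ and $J$. So $g\circ T$ and $g$ have the same norm on each level set of $J$, and the left side is at least $\min|e^{-J/2}-1|\ge c_\beta$. Take the expectation over $p$ and apply the Cauchy--Schwarz inequality. There are at most $Cz^2$ rotors of height $z$, so
\[
c_\beta^2\le C_\beta D_n\sum_kR_k^{1/2+1/50}L_k^4\sum_{z\ge R_k}z^{-2}.
\]
The series converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stat}]
Extend $\nu^n$ to $\Omega$ by independent uniform spins, and let $\nu^\infty$ be a subsequential limit. For local $f$ we have $\nu^n(\gen f)=0$ once $n$ is large. So $\nu^\infty$ is stationary.

Let $x$ be a bit of a bulk rotor $e$ of stage $k>k_0$. By \eqref{e:basic} and \eqref{e:slip},
\[
|\nu^n(\gen_xN)|\le\tfrac14\alpha_x+C_\beta\lambda_{k-1}^2\sum_{v\sim e}\nu^n(\mathsf B_v).
\]
Here $\lambda_{k-1}^2\le R_k^{-1/8}$. A rotor of stage $k$ has at most $C_\beta L_k^2$ bits, and there are at most $CR_k^6$ such rotors. By Lemma~\ref{l:bad} and \eqref{e:scales}, the stages $k\ge k_1$ therefore contribute to the right side of \eqref{e:production} at most
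\[
\tfrac14D_n+C_\beta\sum_{k\ge k_1}L_k^2R_k^{-1/8}\big(R_k^{-1}+R_k^{1/100}D_n\big).
\]
Fix $k_1$ so large that this is at most $\frac34D_n$ for every $n$, which is possible by Lemma~\ref{l:thomson}. Then
\[
-\sum_{x\text{ in stages below }k_1}\nu^n(\gen_xN)\ge\tfrac14\inf_lD_l>0 .
\]
In each of these finitely many terms, $N$ may be replaced by the local function $\sum_{v\sim e}\lambda_vQ_v$, where $e$ is the rotor containing $x$. This function does not depend on $n$ for large $n$. It follows that $\nu^\infty(\gen_xF)\ne0$ for some $x$ and some local $F$. By detailed balance, this is impossible for a Gibbs measure.
\end{proof}

\section{Construction of a periodic orbit}\label{s:per}

We prove Theorem~\ref{t:per} for $d=4$. Again, non-interacting spins take care of larger $d$. Spins now take the values $\pm1$, and we fix $\eps=10^{-4}$.

\subsection{Units}
We need finite systems with a macroscopic observable that responds to very weak fields and relaxes almost as fast as this allows. We build them hierarchically, in the spirit of Dyson's model. The two-scale proof of the logarithmic Sobolev inequality follows ideas from \cite{GOVW09,BB19}. Write $\D=\sum_x\D_x$.

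\begin{lemma}\label{l:unit}
Let $b$ be a sufficiently large fourth power. For every $n=b^l$ there are an even function $U$ and an odd function $X$ of the spins in a cube of $n$ sites in $\Z^4$ with the following properties. Here $\mu\propto e^{-U}$, $\kappa=2n^{-1+\eps}$, and $C$ does not depend on $l$.
\begin{enumerate}[i.]
\item $|X|\le1$ and $\mu(X^2)\ge\frac12$.
\item $|\nabla_xX|\le\kappa$, $|\nabla_xU|\le C$, and $|\nabla_x\nabla_yX|+|\nabla_x\nabla_yU|\le C|x-y|^{-6}$ for $x\ne y$.
\item $\Ent_\mu(g^2)\le Cn^{1+\eps}\D(g)$ for all $g$.
\end{enumerate}
\end{lemma}

For $|h|\le1$ let $\mu_h\propto e^{hX}\mu$ and $m(h)=\mu_h(X)$. The density of $\mu_h$ with respect to $\mu$ lies in $[e^{-2},e^2]$. So property i implies that $m$ is odd with $\frac1{15}\le m'\le1$.

\begin{proof}
For $l=0$ take $U=0$ and let $X$ be the spin. Given $(U,X)$, fill the next cube with $b$ copies, let $S$ be the sum of their observables, and put
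\[
\mu'=\frac12\int_{-1}^1\mu_h^{\otimes b}\,dh,\qquad X'=\tanh(AS/b),\qquad A=1000 .
\]
Thus $U'$ is the sum of the $b$ copies of $U$, minus $\Psi(S)=\log\int_{-1}^1e^{hS}\mu(e^{hX})^{-b}dh$. Note that $|\Psi'|,|\Psi''|\le1$.

\emph{Ad i.} Given $h$, the variable $S/b$ has mean of modulus at least $|h|/15$ and variance at most $1/b$. So $\mu'(X'^2)\ge\frac12$ for large $b$.

\emph{Ad ii.} Put $r=A/b$. By induction $|\nabla_xX|\le2r^l$, and therefore $|\nabla_xU|\le2\sum_{s\geq 0}r^s$. For smooth $F$ we have
\[
|\nabla_x\nabla_yF(S)|\le\|F'\|_\infty|\nabla_x\nabla_yS|+\|F''\|_\infty|\nabla_xS|\,|\nabla_yS| .
\]
Suppose that $x$ and $y$ first lie in a common cube at step $i$. Induction gives $|\nabla_x\nabla_yX|\le8r^{l+i}$, and summing over the steps gives $|\nabla_x\nabla_yU|\le C(b)r^{2i}$. Since $|x-y|\le b^{i/4}$, property ii follows for large $b$.

\emph{Ad iii.} For $f>0$ let $F(h)=\mu_h^{\otimes b}(f)$, and let $\Ent_h$ denote entropy under $\mu_h^{\otimes b}$. The derivative $F'(h)$ is the covariance of $f$ and $S$. Hoeffding's lemma and the entropy inequality give $F'^2\le2bF\Ent_h(f)$. Using the logarithmic Sobolev inequality for the uniform law of $h$, we get
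\[
\Ent_{\mu'}(f)=\E\Ent_h(f)+\Ent(F)\le(1+C_1b)\,\E\Ent_h(f),
\]
with $C_1$ absolute. By bounded perturbation and tensorisation, the logarithmic Sobolev constant of $\mu_h^{\otimes b}$ is at most $e^4$ times that of $\mu$. The Dirichlet form is linear in the measure. So each step multiplies the constant by at most $e^4(1+C_1b)$, which is less than $b^{1+\eps}$ for large $b$.
\end{proof}

Fix such a $b$ that is also a $40$th power. A \emph{unit in the field $h$} evolves with the rates $\exp(-\frac12\nabla_x(U-hX))$, which are reversible for $\mu_h$. Let $T=n^{11/10}$ and drive the unit by the field $\cos(2\pi t/T)$. This chain has a unique $T$-periodic law. Denote the mean of $X$ at time $t$ under this law by $\xi(2\pi t/T)$.

\begin{lemma}\label{l:driven}
As $n\to\infty$, $\|\xi-m\circ\cos\|_{C^3}\to0$. Moreover, for large $n$ and any initial state and time, the total variation distance to the periodic law is at most $n^{-3}$ after time $W=n^{1+2\eps}$.
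\end{lemma}

\begin{proof}
Put $\tau=n^{1+\eps}$, so that $\tau/T\to0$. The relative entropy $y(t)$ of the law of the unit with respect to $\mu_{\cos(2\pi t/T)}$ is at most $Cn$. By Lemma~\ref{l:unit} it satisfies $\dot y\le-cy/\tau+C/T$. So after time $C\tau\log n$ it is small, and any two initial states lead to laws at distance at most $\frac12$. Iterating this $C\log n$ times proves the second claim.

For the first claim, write the periodic law at phase $\theta$ as $(1+u)\rho\,\mu$, where $\rho\mu=\mu_{\cos\theta}$. The forward equation says that for every test function $\psi$,
\[
\frac{2\pi}T\,\mu\big(\partial_\theta(\rho(1+u))\,\psi\big)=-\sum_x\mu(a_x\nabla_xu\,\nabla_x\psi).
\]
The coefficients $\rho$ and $a_x=\frac12\rho c_x$ are bounded below, and each of their $\theta$-derivatives is bounded, uniformly in $n$.

Let $u_r=\partial_\theta^ru$, let $A_r^2=\int\mu(u_r^2)\,d\theta$, and let $E_r^2=\tau\int\D(u_r)\,d\theta$, with integrals over one period. Differentiate the equation $r$ times, take $\psi=u_r$ and integrate. The only term containing $u_{r+1}$ is handled by $\int\mu(\rho u_{r+1}u_r)\,d\theta=-\frac12\int\mu(u_r^2\,\partial_\theta\rho)\,d\theta$. We obtain
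\[
E_r^2\le CE_r\sum_{s<r}E_s+\frac{C\tau}T\Big(1+\sum_{s\le r}A_s^2\Big).
\]
Differentiating $\mu(\rho u)=0$ and using the Poincar\'e inequality implied by Lemma~\ref{l:unit} gives $A_r\le CE_r+C\sum_{s<r}A_s$. By induction, $A_r^2+E_r^2\le C\tau/T$ for $r\le4$ and large $n$. Since $\xi-m\circ\cos=\mu(\rho uX)$, the Sobolev embedding on the circle finishes the proof.
\end{proof}

The planar curve $\zeta(\theta)=(\xi(\theta),\xi(\theta-\frac\pi2))$ is the response of two units to the fields $\cos\theta$ and $\sin\theta$. For large $n$ it is $C^3$-close to $\zeta^*=(m(\cos\theta),m(\sin\theta))$. The curve $\zeta^*$ has uniformly bounded derivatives, winds once around the origin, and satisfies $|\zeta^*|\ge\frac1{15}$ and $\det(\zeta^*,\partial_\theta\zeta^*)\ge\frac1{225}$. So $|\zeta|\ge\frac1{20}$, and $\arg\zeta$ is a diffeomorphism of the circle. Define
\[
\vartheta(Z)=(\arg\zeta)^{-1}(\arg Z).
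\]
Then $\vartheta(\zeta(\theta))=\theta$, and the first three derivatives of $\vartheta$ are bounded on $\{|Z|\ge\frac1{40}\}$, uniformly in $n$. Let $\chi$ be a smooth function on $\R^2$ that vanishes for $|Z|\le\frac1{40}$ and equals one for $|Z|\ge\frac1{30}$.

\subsection{The model}
Choose $l_0$ large and let $l_{j+1}=\lceil1.01\,l_j\rceil$. All constants below are independent of $l_0$ and $j$. Put
\[
n_j=b^{l_j},\qquad T_j=n_j^{11/10},\qquad R_j=n_j^{9/10},\qquad N_j=R_j^4/n_j=n_j^{13/5}.
\]
The ratios $k_j=T_{j+1}/T_j$ are integers, and
\begin{equation}\label{e:rho}
\varrho_j:=k_j^2N_j/N_{j+1}=(n_{j+1}/n_j)^{-2/5}\le n_j^{-1/250}.
\end{equation}
Level $j$ consists of two cubes of side $R_j$, each tiled by $N_j$ units of size $n_j$. Place the cubes of all levels next to each other along a coordinate axis, in increasing order, and leave all other spins free. Let $Z_j\in[-1,1]^2$ be the pair of averages of $X$ over the two cubes. We write $\zeta_j,\vartheta_j,\kappa_j,W_j$ for the objects belonging to $n_j$.

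Define $2\pi$-periodic functions $p_j$ with values in $\R^2$ and $w_j$ with values in $\R$ recursively. Start with $p_0=(\cos,\sin)$. Given $p_j$, let $\bar p_j$ be the mean of $p_j'\cdot\zeta_j$ over a period, and put
\[
w_j'=\bar p_j-p_j'\cdot\zeta_j,\quad w_j(0)=0,\qquad
p_{j+1}=(\cos,\sin)-\frac{k_jN_j}{N_{j+1}}\,\bar p_j\,\nabla\vartheta_{j+1}(\zeta_{j+1}).
\]
By \eqref{e:rho} and induction, $p_j$ and $w_j$ are uniformly bounded in $C^2$. Let
\[
\Phi_j(Z,Z')=\chi(Z')\big[p_j(k_j\vartheta_{j+1}(Z'))\cdot Z+w_j(k_j\vartheta_{j+1}(Z'))\big],
\]
and consider the stochastic Ising model with
\[
H=\sum_{\text{units}}U-\sum_{j\ge0}N_j\Phi_j(Z_j,Z_{j+1}).
\]
The function $\Phi_j$ is affine in its first argument, and on $[-1,1]^4$ we have
\begin{equation}\label{e:Phi}
|\partial_1\Phi_j|\le C,\qquad|\partial_2\Phi_j|+|\partial_1\partial_2\Phi_j|\le Ck_j,\qquad|\partial_2^2\Phi_j|\le Ck_j^2 .
\end{equation}

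\begin{lemma}
This model is admissible.
\end{lemma}

\begin{proof}
A spin flip in level $j$ moves $Z_j$ by at most $\kappa_j/N_j$. So $\nabla_xH$ is uniformly bounded, by \eqref{e:rho} and \eqref{e:Phi}.

In $\nabla_x\nabla_yH$, the terms containing second differences of $U$ or $X$ are at most $C|x-y|^{-6}$. This has a finite first moment on $\Z^4$. The remaining contribution of $N_j\Phi_j$ vanishes unless $|x-y|\le CR_{j+1}$, and it is at most
\[
C\,\frac{k_j\kappa_j\kappa_{j+1}+\varrho_j\kappa_{j+1}^2}{N_{j+1}}\le C\,\frac{k_j\kappa_j\kappa_{j+1}}{N_{j+1}} .
\]
It therefore adds to the sum in \eqref{e:adm} at most
\[
CR_{j+1}^5\frac{k_j\kappa_j\kappa_{j+1}}{N_{j+1}}\le C\Big(\frac{n_{j+1}}{n_j}\Big)^{2+\eps}n_j^{-1/10+2\eps}\le Cn_j^{-1/20},
\]
which is summable in $j$.
\end{proof}

\subsection{Stability of the cascade}
By the mean value theorem, a spin $x$ in level $j$ flips as in a unit in some field $h_x$. This field is the relevant component of
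\[
F_j=\partial_1\Phi_j(Z_j,Z_{j+1})+\frac{N_{j-1}}{N_j}\,\partial_2\Phi_{j-1}(Z_{j-1},Z_j),
\]
evaluated with $Z_j$ moved by at most $2/N_j$. Terms with index $-1$ are omitted.

Put $\theta_j=2\pi t/T_j$, so that $k_j\theta_{j+1}=\theta_j$. If $Z_i=\zeta_i(\theta_i)$ for all $i$, then the definitions of $p_j$ and $w_j$ give
\[
F_j=p_j(\theta_j)+\frac{k_{j-1}N_{j-1}}{N_j}\,\bar p_{j-1}\nabla\vartheta_j(\zeta_j(\theta_j))=(\cos\theta_j,\sin\theta_j).
\]
These are exactly the fields that produce the response $\zeta_j$. We call them the \emph{nominal fields}.

In general, let $\Delta_j=|Z_j-\zeta_j(\theta_j)|$, and let $\eta_j$ be the largest deviation of a field $h_x$ in level $j$ from its nominal value. By \eqref{e:rho} and \eqref{e:Phi},
\begin{equation}\label{e:field}
N_j\eta_j^2\le C\big(\varrho_jN_{j+1}\Delta_{j+1}^2+\varrho_{j-1}N_{j-1}\Delta_{j-1}^2+\varrho_{j-1}^2(N_j\Delta_j^2+1)\big).
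\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:per}]
Keep the levels $0,\dots,J$ and replace $Z_{J+1}$ by $\zeta_{J+1}(\theta_{J+1})$. This is a finite chain with $T_{J+1}$-periodic rates. Run it in its periodic law $\nu^J_t$, and let $y_j=\sup_tN_j\E\Delta_j(t)^2$. These numbers are finite, and $y_{J+1}=0$.

\emph{Step 1: A uniform bound on $y_j$.} Fix $j\le J$ and $t$. On $[t-W_j,t]$, compare the chain with the one that has the same initial law but in which level $j$ evolves in the nominal fields. The rates in level $j$ differ by at most $C\kappa_j\eta_j$, and all rates are bounded above and below. By Girsanov's formula, the relative entropy of the true path law with respect to the modified one is at most
\[
CN_jn_j\kappa_j^2W_j\sup_s\E\eta_j(s)^2\le Cn_j^{4\eps}\sup_sN_j\E\eta_j(s)^2 .
\]
In the modified chain, the units of level $j$ are independent given the initial state. By Lemma~\ref{l:driven}, their means at time $t$ are within $2n_j^{-3}$ of the corresponding components of $\zeta_j(\theta_j)$. Hoeffding's inequality shows that $\exp(cN_j\Delta_j(t)^2)$ has expectation at most $C$ for the modified chain. The entropy inequality and \eqref{e:field} now give
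\[
y_j\le C+Cn_j^{4\eps}\big(\varrho_jy_{j+1}+\varrho_{j-1}y_{j-1}+\varrho_{j-1}^2(y_j+1)\big).
\]
By \eqref{e:rho}, the quantities $n_j^{4\eps}\varrho_j$ and $n_j^{4\eps}\varrho_{j-1}$ tend to zero uniformly in $j$ as $l_0\to\infty$. So for large $l_0$ we have $\max_jy_j\le C+\frac12\max_jy_j$. Hence $y_0\le2C$, uniformly in $J$.

\emph{Step 2: Passing to the limit.} Let $\bar\nu^J_t$ be the average of $\nu^J_{t+iT_0}$ over $0\le i<T_{J+1}/T_0$, extended to $\Omega$ by independent uniform spins. It is $T_0$-periodic in $t$. For every local $f$ and all large $J$,
\[
\bar\nu^J_t(f)-\bar\nu^J_0(f)=\int_0^t\bar\nu^J_s(\gen f)\,ds .
\]
By compactness and equicontinuity, a subsequence converges to a $T_0$-periodic family $(\nu_t)$ that satisfies the same equation. The local functions form a core, so $\nu_t=\nu_0P_t$ and $\nu_0\in\mathscr O$.

By Step 1, $|\nu_t(Z_0)-\zeta_0(2\pi t/T_0)|\le CN_0^{-1/2}$ for all $t$. On the other hand, $|\zeta_0(\pi)-\zeta_0(0)|\ge\frac1{10}$ by Lemma~\ref{l:driven}. For large $l_0$ it follows that $\nu_{T_0/2}\ne\nu_0$, so $\nu_0\notin\mathscr S$.
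\end{proof}

\section{Towards a generalisation}\label{s:open}

\subsection{Translation-invariant rates}
Both examples use structures whose size grows with the distance from the origin. Whether translation-invariant rates can have non-Gibbsian stationary measures in $d\ge3$, or periodic orbits in $d\ge4$, is not decided here. This includes the homogeneous nearest-neighbour Ising model.

\subsection{Finite range and the attractor in three dimensions}
The example of Section~\ref{s:per} satisfies (R4) but has unbounded range, and we do not know a periodic example of finite range. In $d=3$, Theorem~\ref{t:nogo} shows that $\nu P_t$ is close to $\mathscr S$ for a set of times of density one. It leaves open whether $\mathscr A=\mathscr S$.

\end{document}
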